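\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sing}{\operatorname{Sing}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{A linear solution to the Schottky problem}
\author{Claude}
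\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize Jacobians by a rank condition. For $g\ge 9$, an indecomposable principally polarized abelian variety of dimension $g$ is a Jacobian if and only if the cofactors of the bordered Hessian of its theta function span a space of dimension at most $3g-3$ on the theta divisor. The linear relations among these cofactors are then the quadrics through the canonical curve. A third order version holds for all $g\ge 4$. It gives determinantal equations, with no unknowns to eliminate, which define the locus of non-hyperelliptic Jacobians with its reduced structure.
\end{abstract}
\maketitle

\section{Introduction}

All varieties are complex. Let $(A,\Theta)$ be the principally polarized abelian variety (ppav) with period matrix $\tau$, and let
$$\theta(z)=\sum_{\nu\in\ZZ^g}\exp(\pi i\,\nu^t\tau\nu+2\pi i\,\nu^tz)$$
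be the theta function defining $\Theta$. Subscripts denote partial derivatives. Consider the symmetric matrix of size $g+1$
$$B:=\begin{pmatrix}\theta_{ij}&\theta_i\\ \theta_j&\theta\end{pmatrix}.$$
For $1\le i,j,k\le g$ let $B^{ij}$ be the cofactor of the entry $\theta_{ij}$, and put
$$B^{ijk}:=\theta\sum_{a,b,c=1}^gB^{ia}B^{jb}B^{kc}\,(\log\theta)_{abc}.$$
These are theta functions of orders $g$ and $3g+1$. Let $m_2$ and $m_3$ be the dimensions of the spaces spanned by the restrictions to $\Theta$ of the $B^{ij}$ and of the $B^{ijk}$, respectively.

\begin{mthm}
Let $(A,\Theta)$ be an indecomposable ppav of dimension $g\ge4$.
\begin{enumerate}
\item If $(A,\Theta)$ is the Jacobian of a curve $C$, then the linear relations on $\Theta$ among the $B^{ij}$, respectively the $B^{ijk}$, are exactly the quadrics, respectively the cubics, containing the canonical image of $C$. In particular $(m_2,m_3)=(2g-1,3g-2)$ if $C$ is hyperelliptic, and $(m_2,m_3)=(3g-3,5g-5)$ otherwise.
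\item If $(A,\Theta)$ is not a Jacobian, then $m_2\ge3g-3$ and $m_3\ge6g-8$. If moreover $g\ge9$, then $m_2\ge4g-6$.
\end{enumerate}
Thus $(A,\Theta)$ is a Jacobian if and only if $m_3\le5g-5$, and a hyperelliptic Jacobian if and only if $m_2<3g-3$. For $g\ge9$ it is a Jacobian if and only if $m_2\le 3g-3$.
\end{mthm}

The number $3g-3$ here is Riemann's count of moduli. Indeed, the quadrics through a canonical curve form the conormal space to the Jacobian locus. So by (1), at a non-hyperelliptic Jacobian the symmetric matrices $(B^{ij}(z))$, $z\in\Theta$, span the tangent space to that locus.

\medskip
The Schottky problem asks how to recognize Jacobians among all ppav; see \cite{survey} for its history. In genus $4$ the answer is Schottky's modular form. In higher genus, van Geemen \cite{vG} and Donagi \cite{Do} proved that the Jacobian locus is a component of the locus defined by the Schottky--Jung relations. Farkas, Grushevsky and Salvati Manni \cite{FGSM} made this explicit, by writing down polynomials in theta constants whose zero locus has the Jacobian locus as a component. The other components of that zero locus are not known. Further modular forms vanishing on Jacobians were obtained by McCrory, Shifrin and Varley \cite{MSV} from the cubic terms of odd theta functions.

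Exact characterizations were given by Arbarello and De Concini \cite{AD}, Shiota \cite{Sh}, Krichever \cite{Kr} and Schreieder \cite{Sc}, among others, and recently by Grushevsky and Shatsila \cite{GS}, who proved the $\Gamma_{00}$ conjecture. Each of these asks for the existence of auxiliary vectors, points or subvarieties satisfying nonlinear conditions. One passes to equations in $\tau$ by elimination; an effective procedure for finding equations is described in \cite{Gdeg}. In the Main Theorem there is nothing to eliminate, and the equations can be written down at once.

To do this, let $k\in\{2,3\}$, and put $n=g$ if $k=2$ and $n=3g+1$ if $k=3$. For $\sigma\in(\ZZ/(n-1)\ZZ)^g$ let
$$\vartheta_\sigma(z):=\sum_{\nu\equiv\sigma}\exp\left(\pi i\,\frac{\nu^t\tau\nu}{n-1}+2\pi i\,\nu^tz\right).$$
Let $M_k(\tau)$ be the matrix of values of the functions $B^{i_1\ldots i_k}$ and $\theta\,\vartheta_\sigma$ at the points $(\tau a+b)/n$, with $a,b\in\{0,\ldots,n-1\}^g$. It has one column for each function and one row for each point.

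\begin{cor}\label{cor:eq}
Assume that $k=3$ and $g\ge4$, or that $k=2$ and $g\ge9$. The period matrix $\tau$ of an indecomposable ppav is the period matrix of a curve if and only if all minors of $M_k(\tau)$ of size $(n-1)^g+(2k-1)(g-1)+1$ vanish.
\end{cor}

\begin{thm}\label{thm:red}
Let $k=3$ and $g\ge4$. Near the period matrix of any non-hyperelliptic curve, these minors generate the ideal of the Jacobian locus in the Siegel upper half-space.
\end{thm}

Unlike the equations of \cite{FGSM}, ours involve derivatives of theta constants. We make no claim about decomposable ppav, and we do not decide whether the Schottky--Jung relations themselves characterize Jacobians.

\medskip
The idea is to study the Legendre transform $h$ of $\Theta$, a multivalued function on the cotangent space of $A$. Up to common factors, the $B^{ij}$ and $B^{ijk}$ are its second and third derivatives. Linear relations among them are therefore differential equations for $h$ with constant coefficients. For a Jacobian, $h$ is a sum of abelian integrals. This is the description of $\Theta$ as a translation hypersurface, due to Lie, Poincar\'e and Wirtinger (see \cite{Gr,Li}), and the fact that such sums solve constant coefficient equations is familiar from the Abel--Radon transform \cite{He}. The determinant of $B$ on $\Theta$ was studied by de Jong \cite{dJ}.

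For the converse we attach to every indecomposable ppav an irreducible nondegenerate variety $X\subset\PP^{g-1}$, on which the symbols of all these differential equations vanish. It is the support of the Radon transform, in the sense of Brylinski \cite{Br}, of a local system coming from the Gauss map. The construction is in the spirit of Andreotti's proof of the Torelli theorem \cite{An} and of Kr\"amer's microlocal study of Gauss maps \cite{Kra}. Small values of $m_2$ or $m_3$ force $X$ to be a curve or a surface. We exclude the surfaces by using the finiteness of the monodromy of the Gauss map. When $X$ is a curve, we show that it parametrizes reducible Gauss divisors, and then apply a criterion from \cite{GS}.

\smallskip
Section 2 introduces $h$ and computes it for Jacobians. Section 3 proves that its monodromy is irreducible, and Section 4 constructs $X$. Section 5 treats the cases where $X$ is a curve or a surface. Section 6 proves the three statements above.

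\section{The Legendre transform of the theta divisor}

From now on $(A,\Theta)$ is indecomposable, so that $\Theta$ is irreducible, and $g\ge4$. Let $V=\CC^g$ be the tangent space of $A$, and let $\xi_1,\ldots,\xi_g$ be the coordinates on $V^*$. We write $\PP V$ and $\PP V^*$ for the spaces of lines. Consider the irreducible $g$-dimensional variety
$$\Lambda:=\{(z,\xi)\in\Theta_{\rm sm}\times V^*:\ \xi=\rho\,\nabla\theta(z)\text{ for some }\rho\ne0\}.$$
The Gauss map of $\Theta$ is dominant. Hence the projection $\gamma:\Lambda\to V^*$ is a connected finite \'etale cover, say of degree $N$, over the complement $\Omega$ of some homogeneous hypersurface. It is the pullback of the cover of $\PP\Omega$ given by the Gauss map. We have $N\ge2$, as $\Theta$ is not rational.

Locally on $\Omega$, a sheet of $\gamma$ is given by a holomorphic map $\xi\mapsto z(\xi)\in V$, defined up to a period. It is homogeneous of degree $0$ and satisfies $\xi\cdot dz=0$. The \emph{Legendre transform} of $\Theta$ is
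$$h(\xi):=\xi\cdot z(\xi),\qquad\text{so that}\qquad \partial h/\partial\xi_i=z_i .$$
The derivatives of $h$ of order at least two are single-valued regular functions on $\gamma^{-1}(\Omega)$. The Hessian $H=(h_{ij})$ is the differential of $z(\xi)$. It therefore has rank $g-1$, and
\begin{equation}\label{eq:ker}
\ker H(\xi)=\CC\xi .
\end{equation}

\begin{lm}\label{lm:B}
The $B^{ij}$ and $B^{ijk}$ are holomorphic theta functions of orders $g$ and $3g+1$. On $\gamma^{-1}(\Omega)$ we have $\det B\neq0$ and
$$h_{ij}=\frac{B^{ij}}{\rho\,\det B},\qquad h_{ijk}=-\frac{B^{ijk}}{\rho^2(\det B)^3}.$$
\end{lm}

\begin{proof}
Row operations show that $B^{ij}$ is $\theta^g$ times the corresponding cofactor of the matrix $((\log\theta)_{ab})$. The derivatives of $\log\theta$ of order at least two are periodic, so $B^{ij}$ and $B^{ijk}$ transform like $\theta^g$ and $\theta^{3g+1}$.

Give the last row and column of $B$ the index $0$. Then $\sum_aB^{ia}\theta_a=-B^{i0}\theta$. Combining this with
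$$\theta(\log\theta)_{abc}=\theta_{abc}-\frac{\theta_{ab}\theta_c+\theta_{ac}\theta_b+\theta_{bc}\theta_a}{\theta}+\frac{2\theta_a\theta_b\theta_c}{\theta^2},$$
we see that $B^{ijk}$ is holomorphic, and that on $\Theta$
\begin{equation}\label{eq:B3}
B^{ijk}=\sum_{a,b,c}B^{ia}B^{jb}B^{kc}\theta_{abc}+\sum_{\rm cyc}B^{k0}\sum_{a,b}B^{ia}B^{jb}\theta_{ab},
\end{equation}
where the cyclic sum is over $i,j,k$.

Differentiating $\xi=\rho\nabla\theta$ and $\theta=0$ gives $B\cdot(\rho\,dz,\ d\rho)^t=(d\xi,\ 0)^t$. Thus $B$ is invertible where $\gamma$ is \'etale. With $w=B^{-1}$ we get $h_{ij}=w_{ij}/\rho$ and $\partial\rho/\partial\xi_k=w_{k0}$. On $\Theta$ we have $\sum_aw_{ia}\theta_a=0$ and $\sum_{a,b}w_{ia}w_{jb}\theta_{ab}=w_{ij}$. Using these identities and $dw=-w\,dB\,w$, we find
$$-\rho^2h_{ijk}=\sum_{a,b,c}w_{ia}w_{jb}w_{kc}\theta_{abc}+w_{ij}w_{k0}+w_{ik}w_{j0}+w_{jk}w_{i0}.$$
By \eqref{eq:B3} the right side is $B^{ijk}/(\det B)^3$.
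\end{proof}

Let $S=\CC[x_1,\ldots,x_g]$ be the ring of polynomials on $V$. For $F\in S$ let $F(\partial)$ be the operator obtained by substituting $\partial/\partial\xi_i$ for $x_i$. Define a homogeneous ideal $I=\bigoplus_{k\ge2}I_k$ by
$$I_k:=\{F\in S_k:\ F(\partial)h=0\}.$$
It does not depend on the sheet, since $\Lambda$ is irreducible. By Lemma \ref{lm:B},
\begin{equation}\label{eq:mk}
m_k=\dim S_k/I_k\qquad(k=2,3).
\end{equation}

\begin{lm}\label{lm:jac}
If $(A,\Theta)$ is the Jacobian of $C$, then $I$ contains the ideal of the canonical image of $C$.
\end{lm}

\begin{proof}
Let $\omega=(\omega_1,\ldots,\omega_g)$ be the normalized differentials, and put $\omega_\xi=\sum\xi_i\omega_i$. By Riemann's theorem, near a general $\xi$ a sheet has the form $z(\xi)=\sum_{a=1}^{g-1}\int^{p_a(\xi)}\omega+{\rm const}$, where the $p_a(\xi)$ are simple zeros of $\omega_\xi$. Implicit differentiation gives $h_{ij}=-\sum_a\Res_{p_a}\omega_i\omega_j/\omega_\xi$. Differentiating under the residue, for $F\in S_k$ with $k\ge 2$ we get
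$$F(\partial)h=(-1)^{k-1}(k-2)!\,\sum_{a=1}^{g-1}\Res_{p_a}\frac{F(\omega_1,\ldots,\omega_g)}{\omega_\xi^{\,k-1}}.$$
This is zero if $F$ vanishes on the canonical image.
\end{proof}

\section{Monodromy of the Legendre transform}

Number the sheets $z^{(1)},\ldots,z^{(N)}$ over a small ball in $\Omega$, and let $\Gamma$ be the monodromy group, which permutes them transitively. Let $\VV\subset\CC^N$ be the span of the vectors
$$\big(h^{(1)}_{ij}(\xi),\ldots,h^{(N)}_{ij}(\xi)\big),$$
for all $i,j$ and all $\xi$ in the ball. Linear relations among the germs $H^{(a)}$ are preserved by analytic continuation, so $\VV$ is $\Gamma$-invariant. We use the same letter for the corresponding local systems on $\Omega$ and $\PP\Omega$.

\begin{prop}\label{prop:irr}
The representation $\VV$ of $\Gamma$ is faithful and irreducible. In particular it is not trivial.
\end{prop}

\begin{proof}
If $H^{(a)}=H^{(b)}$ as germs, then $z^{(a)}-z^{(b)}$ is a constant $c\in A$, and $\Theta+c=\Theta$. Since the polarization is principal, $c=0$ and $a=b$. This proves faithfulness.

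Let $e=(e_{ab})$ be an endomorphism of $\CC^N$ commuting with $\Gamma$. For each $i$, the expression $\sum_be_{ab}\,dz_i^{(b)}$ on the $a$-th sheet defines a rational $1$-form on $\Theta$. On a smooth projective model of the Galois closure of the Gauss map, every $z^{(b)}$ is a morphism to $A$, so the pullback of this form is regular. Hence the form is regular on a resolution $\widetilde\Theta$ of $\Theta$.

By Ein and Lazarsfeld \cite{EL}, $\Theta$ has rational singularities. Thus $h^1(\calO_{\widetilde\Theta})=h^1(\calO_\Theta)=g$, and the $dz_i$ span all regular $1$-forms on $\widetilde\Theta$. So there is a constant $g\times g$ matrix $M$ with
$$\sum_be_{ab}H^{(b)}=MH^{(a)}\qquad\text{for all }a.$$
Multiplying on the left by $\xi^t$ and using \eqref{eq:ker}, we get $\xi^tMH^{(a)}=0$. By \eqref{eq:ker} again, $M^t\xi\in\CC\xi$ for all $\xi$ in the ball. Therefore $M$ is scalar, and $e$ acts on $\VV$ as a scalar. Applying this to an equivariant projector onto a subrepresentation of $\VV$ proves irreducibility.
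\end{proof}

\section{The Radon transform and the variety $X$}

Let $p$ and $q$ be the projections of the point--hyperplane incidence variety to $\PP V^*$ and $\PP V$. The Radon transforms of constructible complexes are $\calR=Rq_*p^*[g-2]$ and $\calR^\vee=Rp_*q^*[g-2]$. Thus the stalk of $\calR(P)$ at $U\in\PP V$ is $R\Gamma(U^\perp,P)[g-2]$. We call a complex \emph{constant} if it is a direct sum of shifts of the constant sheaf.

Let $\calD=\CC\langle\xi_i,\partial/\partial\xi_i\rangle$ be the Weyl algebra. A $\calD$-module is an $S$-module via $F\mapsto F(\partial)$, and its support as an $S$-module is by definition the support of its Fourier transform. To a simple perverse sheaf $P$ on $\PP V^*$ we associate the simple regular holonomic $\calD$-module $\calM(P)$ corresponding to the intermediate extension of the shifted pullback of $P$ to $V^*\setminus\{0\}$. We use the following results of Brylinski.

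\begin{thm}[\cite{Br}]\label{thm:Br}
Let $P$ be a simple nonconstant perverse sheaf of geometric origin on $\PP V^*$. There is a simple nonconstant perverse sheaf $\calN$ on $\PP V$ such that
$$\calR(P)\simeq\calN\oplus(\text{constant}),\qquad\calR^\vee(\calN)\simeq P\oplus(\text{constant}).$$
The support of the Fourier transform of $\calM(P)$ is the affine cone over the support of $\calN$.
\end{thm}

The first assertion is Radon inversion modulo constant sheaves, together with the decomposition theorem \cite{BBD}. The second is the comparison of the Radon and Fourier transforms; see also \cite{DE}.

We apply this to the intersection complex $P:=IC(\VV)$ on $\PP V^*$. It is simple and nonconstant by Proposition \ref{prop:irr}, and it is of geometric origin because $\Gamma$ is finite. Define
$$X:=\operatorname{supp}\calN\subset\PP V .$$
As $\calN$ is simple, $X$ is irreducible, and $\calN$ is the intersection complex of an irreducible local system $\calL$ on a dense open subset of $X$.

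\begin{prop}\label{prop:X}
Every element of $I$ vanishes on $X$, and $X$ lies in no hyperplane.
\end{prop}

\begin{proof}
Let $\calE\subset\gamma_*\calO$ be the algebraic flat subbundle on $\Omega$ whose flat sections form $\VV$. By the definition of $\VV$, the $h_{ij}$ are sections of $\calE$. The module $\calM=\calM(P)$ is the minimal extension of $\calE$. Since $\calE$ is irreducible, $\calM$ is contained in every nonzero $\calD$-submodule of $H^0(\Omega,\calE)$.

The sections killed by some power of $I$ form a $\calD$-submodule, because $[F(\partial),\xi_i]=(\partial F/\partial x_i)(\partial)$. This submodule contains the $h_{ij}$, so it contains $\calM$. The first claim now follows from Theorem \ref{thm:Br}.

Suppose that a nonzero linear form $\ell\in S_1=V^*$ vanishes on $X$. Then $\ell(\partial)$ is locally nilpotent on $\calM$, so it kills some nonzero $f\in\calM$, and hence all derivatives of $f$. By irreducibility these derivatives generate $\calE$ over $\calO_\Omega$. They are flat along the lines $\xi+\CC\ell$, so $\VV$ has trivial monodromy on the intersection of any such line with $\Omega$. By faithfulness, the cover $\gamma$ splits there. Each sheet then gives a rational map from the line to $A$, which must be constant. Thus $H\ell=0$ identically, contradicting \eqref{eq:ker}.
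\end{proof}

\section{The cases where $X$ is a curve or a surface}

For $U\in\PP V$, the \emph{Gauss divisor} $G_U\subset\Theta$ is the zero locus of the directional derivative $\partial_U\theta$. The following criterion answers a question of Smith and Varley. Grushevsky and Shatsila deduce it from Schreieder's theorem \cite{Sc} on curve summands of theta divisors.

\begin{thm}[{\cite[Proposition 11]{GS}}]\label{thm:GS}
An indecomposable ppav of dimension $g\ge4$ is a Jacobian if there is a nondegenerate irreducible curve in $\PP V$ whose general point $U$ has reducible Gauss divisor $G_U$.
\end{thm}

\begin{prop}\label{prop:curve}
If $X$ is a curve, then $(A,\Theta)$ is a Jacobian.
\end{prop}

\begin{proof}
Let $U\in X$ be general. Only finitely many hyperplanes miss $\PP\Omega$, so $U^\perp$ meets $\PP\Omega$. The stalk of $\calN$ at $U$ is nonzero in degree $-1$. Writing $P'=P[1-g]$, we conclude that $H^{2g-4}(U^\perp,P')\ne0$.

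The sheaves $\calH^b(P')$ vanish for $b<0$, and for $b\ge1$ their supports have dimension at most $g-2-b$. Hence $H^{2g-4-b}(U^\perp,\calH^b(P'))=0$ for $b\ge1$. It follows that
$$0\ne H^{2g-4}\big(U^\perp,\calH^0(P')\big)=H_c^{2g-4}(U^\perp\cap\PP\Omega,\VV).$$
Since $\dim U^\perp=g-2$, the last group is the space of coinvariants of $\pi_1(U^\perp\cap\PP\Omega)$ in $\VV$.

The permutation representation $\CC^N$ contains $\CC\oplus\VV$ as a direct summand, so its space of coinvariants has dimension at least two. This means that the preimage of $U^\perp\cap\PP\Omega$ under the Gauss map is disconnected. That preimage is open in $G_U$, so $G_U$ is reducible. Theorem \ref{thm:GS} applies, by Proposition \ref{prop:X}.
\end{proof}

For surfaces we use the inverse transform. By Theorem \ref{thm:Br}, the cohomology of $\calN$ on the hyperplane sections $X_\xi:=X\cap\xi^\perp$ has finite monodromy as $\xi$ varies in $\Omega$.

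\begin{lm}\label{lm:node}
If $X$ is a surface, then it is a cone over a curve or the tangent surface of a curve.
\end{lm}

\begin{proof}
These are the only surfaces whose dual variety is not a hypersurface \cite{GH}. Suppose that the dual variety $X^\vee$ is a hypersurface, and let $\xi$ be a general point of it. Then $X_\xi$ has a node at a general point $x\in X$, and near $x$ the complex $\calN$ is a shifted local system.

Restrict $K=\calR^\vee(\calN)$ to a general line through $\xi$. By properness, the vanishing cycles of $K$ at $\xi$ are the hypercohomology of the vanishing cycle complex of $\calN$ for the corresponding pencil. The point $x$ is isolated in the support of this complex, so it contributes a nonzero direct summand. The monodromy acts trivially on this summand, as it does on the vanishing cycle of a node of a curve.

On the other hand, near $\xi$ the restriction of $K$ to the line is, up to shift and constant summands, the direct image of $\VV$ from a punctured disc. If $T$ is the local monodromy, its space of vanishing cycles is $\VV/\VV^T$. As $T$ has finite order, it has no eigenvalue $1$ on this space. This is a contradiction.
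\end{proof}

To exclude cones we need a fact about the Burau representation.

\begin{lm}\label{lm:burau}
Let $Y$ be an open disc with seven punctures. Let $\CC_\lambda$ be the rank one local system on $Y$ with monodromy $\lambda\ne1$ around each puncture. Then the braid group acts on the image of $H^1_c(Y,\CC_\lambda)\to H^1(Y,\CC_\lambda)$ through an infinite group.
\end{lm}

\begin{proof}
This image is the six-dimensional reduced Burau representation modulo the radical of the intersection pairing; see \cite{Sq,Mc}. It is spanned by vectors $e_1,\ldots,e_6$, of which consecutive ones pair nontrivially, and the $i$-th standard generator acts as a pseudo-reflection along $e_i$ with determinant $-\lambda^{\pm1}$. In particular the representation is irreducible.

Suppose the group is finite. Then $\lambda$ is a root of unity. The representation is defined over $\QQ(\lambda)$, so we may replace $\lambda$ by a Galois conjugate. The norm of $1-\lambda$ is a nonzero integer, so we may assume $|1-\lambda|\ge1$, and then that $\lambda=e^{i\varphi}$ with $\pi/3\le\varphi\le\pi$.

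In a suitable basis of the Burau representation, the invariant Hermitian form is tridiagonal, with $2\cos(\varphi/2)$ on the diagonal and $-1$ next to it \cite{Sq}. Its eigenvalues are
$$2\cos(\varphi/2)-2\cos(j\pi/7),\qquad 1\le j\le6.$$
The first is negative and the last is positive. An irreducible finite group cannot preserve an indefinite Hermitian form.
\end{proof}

\begin{prop}\label{prop:cone}
If $g\ge9$, then $X$ is not a two-dimensional cone.
\end{prop}

\begin{proof}
Suppose $V=\CC v\oplus V'$, and $X$ is the cone with vertex $v$ over a curve $Z\subset\PP V'$. This curve is nondegenerate. We will show that hyperplane sections passing close to the vertex have infinite monodromy.

\smallskip
\emph{Step 1: a local model.}
Let $U(t)$ parametrize $Z$ near a general point, for $t$ in a small disc $D$. Then $(t,u)\mapsto[uv+U(t)]$ identifies $D\times\CC$ with an open subset of $X$. On this subset $\calN[-2]=j_*\calL$, where $j$ is the inclusion of the complement of finitely many disjoint graphs $u=u_\alpha(t)$. After rescaling $v$ we may assume $|u_\alpha|<1/2$.

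The fundamental group of a general punctured ruling maps onto a normal subgroup of the monodromy group of $\calL$. So $\calL$ is semisimple on a ruling, and hence over $D$. If it were trivial on a ruling, then away from the vertex $\calN$ would be pulled back from $Z$. Every hyperplane section missing the vertex projects isomorphically onto $Z$, so $\VV$ would be trivial, which is false.

Thus over $D$ there is a nontrivial irreducible direct summand $\calL'$ of $\calL$. On the region $|u|\ge1$ it is given by a vector space $L$ with a monodromy operator $T$.

\smallskip
\emph{Step 2: hyperplane sections near the vertex.}
A hyperplane $\xi$ missing $v$ has the equation $\ep u=f(t)$, where $\ep\ne0$ and $f$ is a linear form in $U(t)$. Since $\dim V'\ge8$ and the point of $Z$ is general, the $7$-jet of $f$ at $0$ can be prescribed arbitrarily. Choose $f_0$ vanishing to order exactly $7$, and shrink $D$ so that $f_0$ has no other zero on $\overline D$. Every $f$ close to $f_0$ has seven zeros in $D$, and loops of such $f$ with simple zeros realize all braids.

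Consider the connected open set of pairs $(\ep,f)$ where $f$ is close to $f_0$ and has simple zeros in $D$, and $\ep$ is small in terms of $f$. Identify the part of $X_\xi$ over $D$ with $D$, and let $\calG$ be the restriction of $j_*\calL'$ to it. The image $E$ of $H^1_c(D,\calG)\to H^1(D,\calG)$ forms a local system on this parameter set. The map factors, compatibly with monodromy, through $H^{-1}(X_\xi,\calN)$. Any loop can be moved slightly to lie in $\Omega$. Therefore $E$ has finite monodromy.

The set $\{|f|<|\ep|\}$ consists of seven discs $D_1,\ldots,D_7$, each isotopic to the disc $|u|<1$ in a ruling. Let $D'$ be their complement in $D$. On $D'$ the sheaf $\calG$ is the local system with fibre $L$ and monodromy $T$ around each hole. Since $\calL'$ has no coinvariants, $H^2_c(D_i,\calG)=0$. Hence
\begin{equation}\label{eq:surj}
H^1_c(D,\calG)\longrightarrow H^1_c(D',L)=H^1(\overline{D'},\partial D;L)
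\end{equation}
is surjective. So the image $E'(L)$ of $H^1_c(D',L)\to H^1(D',L)$ is a quotient of $E$, and it too has finite monodromy.

\smallskip
\emph{Step 3: the contradiction.}
Suppose that $T$ has an eigenvalue $\lambda\ne1$, with generalized eigenspace $L_\lambda$. Then $E'(L_\lambda)$ is a summand of $E'(L)$. An eigenvector gives an inclusion $\CC_\lambda\subset L_\lambda$. It is injective on $H^1(D',\cdot)$, because the quotient has no invariants. Thus $E'(\CC_\lambda)\subset E'(L)$. As $\CC_\lambda$ has no cohomology on the circles $\partial D_i$, the space $E'(\CC_\lambda)$ is the representation of Lemma \ref{lm:burau}. Its monodromy is infinite, a contradiction.

So $T$ is unipotent. Then $\ker(T^7-1)=\ker(T-1)$, which says that $H^0(\overline{D'},L)\to H^0(\partial D,L)$ is onto. Hence $E'(L)=H^1_c(D',L)\simeq L^6$. Let $\mu$ be the monodromy as $\ep$ turns once around $0$, with $f$ fixed. It acts on $L^6$ by $T^{\pm1}$, and it has finite order there. So $T=1$.

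Now $\calG$ is constant on $D'$, and $\mu$ is the product of the Dehn twists, all in the same direction, along the circles $\partial D_i$. Let $\calG^\vee$ be defined like $\calG$, from the dual of $\calL'$. Take $a\in H^1_c(D,\calG)$ and $b\in H^1_c(D,\calG^\vee)$, with periods $a_i\in L$ and $b_i\in L^*$ along $\partial D_i$. The Picard--Lefschetz formula gives
$$\langle\mu^ra-a,\ b\rangle=\pm\, r\sum_{i=1}^7\langle a_i,b_i\rangle\qquad(r\in\ZZ).$$
By \eqref{eq:surj} and its analogue for $\calG^\vee$, the only constraints on the periods are $\sum a_i=0$ and $\sum b_i=0$. We can therefore make the sum nonzero. The left side depends only on the image of $\mu^ra-a$ in $H^1(D,\calG)$. So $\mu$ has infinite order on $E$, which is again a contradiction.
\end{proof}

\section{Hilbert functions: proof of the main theorem}

Let $H_X$ be the Hilbert function of $X$. By \eqref{eq:mk} and Proposition \ref{prop:X}, we have $m_k\ge H_X(k)$. We recall the classical lower bounds for $H_X$.

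\begin{lm}\label{lm:hilb}
Let $Y\subset\PP^{g-1}$ be irreducible and nondegenerate.
\begin{enumerate}
\item If $\dim Y\ge2$, then $H_Y(2)\ge3g-3$ and $H_Y(3)\ge6g-8$.
\item If $\dim Y\ge3$, or if $Y$ is the tangent surface of a curve, then $H_Y(2)\ge4g-6$.
\end{enumerate}
\end{lm}

\begin{proof}
For a general hyperplane section $Y'$ one has $H_Y(k)\ge\sum_{j\le k}H_{Y'}(j)$. If $\dim Y\ge d$, then after $d$ sections we reach a set spanning $\PP^{g-1-d}$, whose Hilbert function is at least $g-d$ in positive degrees. Hence
$$H_Y(k)\ge\binom{k+d}{d}+(g-1-d)\binom{k+d-1}{d}.$$
This gives all the claims except the one on tangent surfaces.

Near a general point, and in suitable coordinates $x_0,\ldots,x_{g-1}$, a nondegenerate curve is given by $U(t)=(t^i+\cdots)_{0\le i\le g-1}$. A quadric $Q$ contains the tangent surface exactly when $Q(U)=Q(U')=0$. By rescaling $t$ and the coordinates, we see that the rank of $Q\mapsto(Q(U),Q(U'))$ is at least its value for $U=(t^i)$. In that case $x_ix_j\mapsto(t^{i+j},\,ij\,t^{i+j-2})$. The monomials with $i+j=s$ contribute rank $2$ for $2\le s\le2g-4$, and rank $1$ for each of the four remaining values of $s$. The total is $4g-6$.
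\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) By Lemma \ref{lm:jac} and Proposition \ref{prop:X}, $X$ is a nondegenerate subvariety of the canonical image of $C$, so it equals that image. The same two statements now show that $I$ is the ideal of the canonical image. The values of $m_2$ and $m_3$ follow from Max Noether's theorem if $C$ is not hyperelliptic. If $C$ is hyperelliptic, they are those of the rational normal curve of degree $g-1$.

(2) Since $X$ is nondegenerate, it is not a point, and by Proposition \ref{prop:curve} it is not a curve. So Lemma \ref{lm:hilb}(1) gives $m_2\ge3g-3$ and $m_3\ge6g-8$. If $g\ge9$, then by Lemma \ref{lm:node} and Proposition \ref{prop:cone} either $\dim X\ge3$ or $X$ is a tangent surface. Lemma \ref{lm:hilb}(2) then gives $m_2\ge4g-6$.

The final assertions follow, since $6g-8>5g-5$ and $4g-6>3g-3$ for $g\ge4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eq}]
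The theta functions of order $n$ vanishing at all $n$-torsion points form a subrepresentation of the theta group. It is a proper one, since $|n\Theta|$ has no base points, so it is zero by irreducibility. The rank of $M_k(\tau)$ is therefore the dimension of the span of the functions indexing its columns. The $(n-1)^g$ functions $\theta\vartheta_\sigma$ are a basis of the theta functions of order $n$ vanishing on $\Theta$. So the rank is $(n-1)^g+m_k$, and the Main Theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Let $\tau$ be the period matrix of a non-hyperelliptic curve $C$. The scheme defined by the minors contains the Jacobian locus, which has dimension $3g-3$. It suffices to show that its tangent space at $\tau$ has dimension at most $3g-3$.

Let $\dot\tau$ be a tangent vector, and denote derivatives along it by dots. By the heat equation, the value of $\dot\theta$ at a double point of $\Theta$ is a nonzero multiple of the pairing of $\dot\tau$ with the tangent cone there. By Green's theorem \cite{Gre}, these tangent cones span the space $I_2$ of quadrics through $C$, whose annihilator has dimension $3g-3$. So it is enough to prove that $\dot\theta$ vanishes on $\Sing\Theta=W^1_{g-1}(C)$. The facts on special divisors used below can be found in \cite{ACGH}.

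The rank of $M_3(\tau)$ is exactly one less than the size of the minors. Hence every vector in its kernel extends to first order along $\dot\tau$. By Lemma \ref{lm:B} and the previous proof, for each $F\in I_3$ there is $\dot F\in S_3$ such that, on every sheet,
\begin{equation}\label{eq:dot}
F(\partial)\dot h=-\dot F(\partial)h .
\end{equation}
Differentiating $\theta(z(\xi))=0$ along $\dot\tau$, with $\xi$ fixed, gives $\dot h=\xi\cdot\dot z=-\rho\,\dot\theta(z)$.

Suppose that $\dot\theta$ does not vanish on a component $Z$ of $W^1_{g-1}(C)$. We have $\dim Z=g-4$, and $h^0(L)=2$ for general $L\in Z$. Let $\Delta\subset V^*=H^0(K_C)$ be the closure of the set of products $ss^*$, where $s\in H^0(L)$ and $s^*\in H^0(K_C-L)$ for such $L$. A canonical divisor has only finitely many subdivisors, so $\Delta$ is an irreducible hypersurface, say $\Delta=\{\delta=0\}$.

Near a general point $ss^*$ of $\Delta$, take a sheet given by $g-1$ zeros of $\omega_\xi$ that tend to the divisor of $s$. Along it $z$ tends to the singular point $L$, so $\rho$ tends to infinity. The Puiseux expansion of $\dot h$ therefore starts with a nonzero multiple of $\delta^{-a}$, for some $a>0$. The coefficient of $\delta^{-a-3}$ in $F(\partial)\dot h$ is then a nonzero multiple of $F(\nabla\delta)$. Since $h$ is bounded, the right side of \eqref{eq:dot} is $O(\delta^{-3})$. Thus $F(\nabla\delta)=0$ on $\Delta$ for all $F\in I_3$. The canonical curve is cut out by cubics, so the tangent space to $\Delta$ at $ss^*$ is $H^0(K_C-x)$ for some $x\in C$.

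This tangent space contains $s\,H^0(K_C-L)$ and $s^*H^0(L)$. General $s$ and $s^*$ have no common zero outside the base loci of the two pencils. So $x$ is a base point of one of them, and by symmetry we may assume it is a base point of $|L|$. In particular $x$ depends only on $L$.

Put $L'=L-x$. The pairs $(L',x)$ vary in a family of dimension $g-4$, whereas $\dim W^1_{g-2}(C)\le g-5$ by Martens' theorem. For $g=4$ this is already impossible. For $g\ge5$ the family is dense in $Z'\times C$, for a component $Z'$ of $W^1_{g-2}(C)$. So $x$ is general with respect to $L'$. Let $s'\in H^0(L')$ correspond to $s$. Letting $x$ move, we see that $\Delta$ contains the linear space $s'H^0(K_C-L')$, which passes through $ss^*$. All elements of this space must then vanish at $x$. But $s'(x)\ne0$, and the general point $x$ is not a base point of $|K_C-L'|$. This contradiction completes the proof.
\end{proof}

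\begin{rem}
The hypothesis $g\ge9$ was used only to exclude cones. A quadric containing a nondegenerate cone is singular at the vertex. So for $4\le g\le8$ the inequality $m_2\le4g-7$ still implies that $(A,\Theta)$ is a Jacobian, provided the quadrics in $I_2$ have no common singular point. We do not know whether this proviso is needed, nor whether a single linear relation among the $B^{ij}$ on $\Theta$ already characterizes Jacobians.
\end{rem}

\end{document}
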